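\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\sI}{\mathscr I}
\newcommand{\sfE}{\mathsf E}
\newcommand{\sfT}{\mathsf T}
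\newcommand{\fE}{\mathfrak E}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bE}{\mathbf E}
\newcommand{\bSt}{\mathbf{St}}
\newcommand{\bIrr}{\mathbf{Irr}}
\newcommand{\bHol}{\mathbf{Hol}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\wt}{\widetilde}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The derived moduli of Stokes data beyond good formal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Porta and Teyssier proved that the Stokes data attached to a good sheaf of irregular values form a locally geometric derived stack. We remove the goodness assumption, by showing that the splitting condition in the definition of a Stokes functor is automatic. We then construct a locally geometric derived stack over $\Z$ whose complex points are all the holonomic complexes on a smooth quasi-projective variety, and in which the stacks of good Stokes data are open. Over $\C$, the locus of holonomic modules is a disjoint union of quotients of derived affine schemes of finite presentation by general linear groups.
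\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An algebraic flat bundle with regular singularities is determined by its monodromy. In the irregular case one must also remember how fast the flat sections grow at infinity. They behave like the exponentials of finitely many meromorphic functions, the \emph{irregular values}, and the resulting filtrations are the \emph{Stokes data}. On a curve, Stokes data are parametrized by the wild character varieties of \cite{Boalch,BY}. Porta and Teyssier \cite{PT} constructed the corresponding derived stacks in every dimension. They work in the following setting, under one further assumption.

\begin{situation}\label{situation}
Let $X$ be a connected complex manifold with a smooth compactification, $D\subset X$ a strict normal crossing divisor, $U=X\setminus D$, and $\pi\colon\wt X\to X$ the real blow-up along $D$. Let $\sI$ be a non-empty sheaf of possibly ramified irregular values on $\wt X$ (Recollection~\ref{rec:values}). Its germs at $x$ are ordered by declaring $a\le_x b$ when $e^{a-b}$ has moderate growth near $x$.

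We fix a finite subanalytic stratification $P$ of $\wt X$ for which $\sI$ is a constructible sheaf of posets. Subanalyticity is understood up to infinity, as it is used in \cite[\S7.3]{PT}. Such a $P$ always exists if $X$ is compact (Lemma~\ref{lem:order}), hence also if $(D,\sI)$ extends to a compactification. We write $\cI\to\Pi_\infty(\wt X,P)$ for the associated cocartesian fibration over the $\infty$-category of exit paths.
\end{situation}

Let $\cE$ be a presentable stable $\infty$-category. A functor $F\colon\cI\to\cE$ is \emph{cocartesian} if $\gamma_!F_x\to F_y$ is an equivalence for every exit path $\gamma\colon x\to y$, where $\gamma_!$ is the left Kan extension along $\cI_x\to\cI_y$. It is \emph{punctually split} if every $F_x$ has the form $a\mapsto\bigoplus_{b\le_x a}V_b$. A \emph{Stokes functor} is a functor with both properties. These form an $\infty$-category $\St_{\cI,\cE}$. For an animated commutative ring $A$, let $\St_{\cI,A,\omega}\subset\St_{\cI,\Mod_A}$ be spanned by the functors with perfect values, and put
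\[ \bSt_\cI(\Spec A)=(\St_{\cI,A,\omega})^\simeq . \]
Let $\bSt^r_\cI\subset\bSt_\cI$ be the locus where the values are projective and the underlying local system has rank $r$.

The main theorem of \cite{PT} says that $\bSt_\cI$ is locally geometric and locally of finite presentation when $\sI$ is \emph{good}. Building on it, Lampetti \cite{Lampetti} constructed good moduli spaces for flat Stokes functors. In the regular case, Haine, Porta and Teyssier \cite{HPT26} went from local systems to all constructible complexes, and Lampetti and Pernice \cite{LP} proved that the moduli spaces of perverse sheaves are quasi-affine. For boundedness results on the de Rham side, see \cite{Moc26}.

Two restrictions remain in the irregular case. Goodness excludes sets of irregular values as simple as $\{0,z_2/z_1\}$ or $\{1/z_1,1/z_2\}$. Moreover, the theory covers flat bundles, but not general holonomic $\cD$-modules. We remove both restrictions. The first step is the following result, which appears to be new even for good $\sI$.

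\begin{thm}[\S\ref{subsec:splitting}]\label{thm:splitting}
In Situation~\ref{situation}, every cocartesian functor $\cI\to\cE$ is a Stokes functor.
\end{thm}

This is a geometric fact. Over a point every functor is cocartesian, while a functor on $\{a<b\}$ is split only if $F(a)\to F(b)$ has a retraction. Since cocartesian functors have good formal properties, we obtain the main theorem of \cite{PT} with no goodness assumption.

\begin{thm}[\S\ref{subsec:geometricity}]\label{thm:geometricity}
In Situation~\ref{situation}, let $k$ be an animated commutative ring.
\begin{enumerate}
\item The $k$-linear $\infty$-category $\St_{\cI,\Mod_k}$ is presentable, stable and of finite type.
\item The prestack $\bSt_\cI$ is a locally geometric derived stack locally of finite presentation over $k$. Its tangent complex at $F\colon\cI\to\Perf_A$ is $\Hom_{\Fun(\cI,\Mod_A)}(F,F)[1]$.
\item The substack $\bSt^r_\cI$ is open, and $\bSt^r_\cI\simeq[\Spec B/\GL_r]$ for an animated $k$-algebra $B$ of finite presentation.
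\end{enumerate}
\end{thm}

To go beyond flat bundles we use the enhanced sheaves of Tamarkin \cite{Tamarkin} and D'Agnolo--Kashiwara \cite{DK}. Their $\R$-constructible version with coefficients in $A$ is a stable $\infty$-category $\sfE(X;A)$, defined in \S\ref{sec:enhanced}. The irregular Riemann--Hilbert correspondence is a contravariant embedding $\Sol$ of $D^b_{\mathrm{hol}}(\cD_X)$ into the homotopy category of $\sfE(X;\C)$. Its image was described by Mochizuki \cite{MocCurve}, Kuwagaki \cite{Kuwagaki} and Ito \cite{Ito20,Ito23}. Following the last two authors, we consider enhanced sheaves which are given by Stokes data on the strata of an algebraic stratification. Let $\bIrr(X)$ be their moduli functor (Definition~\ref{def:Irr}).

\begin{thm}[\S\ref{subsec:Irr}]\label{thm:Irr}
Let $X$ be a smooth connected quasi-projective complex variety.
\begin{enumerate}
\item $\bIrr(X)$ is a locally geometric derived stack locally of finite presentation over $\Z$. Its tangent complex at an $A$-point $K$ is $\Hom_{\sfE(X;A)}(K,K)[1]$.
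\item For every smooth projective compactification of $X$ by a strict normal crossing divisor and every good sheaf of irregular values on it, $\bSt_\cI$ is an open substack of $\bIrr(X)$.
\item The $\C$-points of $\bIrr(X)$ are exactly the $\Sol(M)$ for $M\in D^b_{\mathrm{hol}}(\cD_X)$. At such a point, the $i$-th cohomology of the tangent complex is $\operatorname{Ext}^{i+1}_{\cD_X}(M,M)$.
\end{enumerate}
\end{thm}

Our last result provides wild character varieties for arbitrary holonomic modules. The \emph{class} of $M$ is the element $[M]$ defined by $\Sol(M)$ in the Grothendieck group $K_0(\sfE(X;\C))$.

\begin{thm}[\S\ref{subsec:Hol}]\label{thm:Hol}
Let $X$ be as in Theorem~\ref{thm:Irr}. The holonomic $\cD_X$-modules are the $\C$-points of an open substack $\bHol(X)\subset\bIrr(X)_\C$. It is the disjoint union of the open substacks $\bHol_\nu(X)$ of modules of class $\nu$. Each $\bHol_\nu(X)$ is equivalent to an open and closed substack of $\bSt^r_\cI$, for some $r$ and some good sheaf of irregular values on a compactification of an affine space. In particular
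\[ \bHol_\nu(X)\simeq[\Spec B/\GL_r] \]
for an animated $\C$-algebra $B$ of finite presentation. Its truncation has an affine good moduli space of finite type, whose $\C$-points are the semisimple holonomic modules of class $\nu$.
\end{thm}

Unlike the representability statements, Theorem~\ref{thm:Hol} is proved only over $\C$, because its proof uses $\cD$-modules.

Several ideas come from earlier work. The dévissage by levels and the propagation of the splitting of a minimal element are adapted from \cite{PT,PT24}, where the latter method is credited to Mochizuki. There they are applied to functors already known to be punctually split. Here they are used to prove punctual splitness, together with the remark that splitness can be tested after refining the order. The sheaf-theoretic view on moduli of Stokes data appears for curves in \cite{STWZ}. The construction of a moduli stack as a union over stratifications follows \cite{HPT26}. Both representability results rest on the theorem of Toën and Vaquié \cite{TV}.

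\medskip
\paragraph{\textbf{Linear overview}}
Section~\ref{sec:split} proves a splitting theorem on the real line. Section~\ref{sec:nongood} deduces Theorems~\ref{thm:splitting} and~\ref{thm:geometricity}. In \S\ref{sec:enhanced} we show that enhanced sheaves form a filtered union of smooth and proper $\infty$-categories, and so have a locally geometric moduli stack. In \S\ref{sec:comparison} we embed good Stokes data in it as an open substack, using Theorem~\ref{thm:splitting} again. Section~\ref{sec:holonomic} proves Theorems~\ref{thm:Irr} and~\ref{thm:Hol}.

\begin{notation}
Rings $k,A,B$ are animated commutative rings, $\cE$ is a presentable stable $\infty$-category, and $\Hom$ denotes the complex of morphisms. \emph{Definable} means globally subanalytic. We use triangulation, stratification by cells, curve selection, Puiseux expansions and Hardt triviality for definable sets; see \cite{vdD,vdDM}.
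\end{notation}

\section{Split functors}\label{sec:split}

\subsection{Functors on a finite poset}

Let $I$ be a finite poset and $F\colon I\to\cE$ a functor. For a lower set $S\subset I$ put $F(S)=\colim_SF$, and put
\[ \Gr_aF=\cofib\big(F(I_{<a})\to F(a)\big). \]
For $V\in\cE$, let $\gen aV$ be the left Kan extension of $V$ along $\{a\}\to I$. Its value is $V$ on $I_{\ge a}$ and $0$ elsewhere. We say that $F$ is \emph{split} if it is a finite sum of such functors.

\begin{recollection}\label{rec:posets}
We use the following elementary facts.
\begin{enumerate}
\item The $\gen aV$ generate $\Fun(I,\cE)$ under cofibres and shifts. Indeed, if $F$ is supported on an upper set $T$ and $a$ is minimal in $T$, the cofibre of $\gen aF(a)\to F$ is supported on $T\setminus\{a\}$. Hence a transformation between exact functors is an equivalence once it is so on the $\gen aV$. This proves the next two assertions.
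\item For a morphism of finite posets $f\colon I\to J$ we have $f_!\gen aV=\gen{f(a)}V$, and $(f_!F)(T)\simeq F(f^{-1}T)$ for every lower set $T$. If $f$ is injective, then $\Gr_aF\simeq\Gr_{f(a)}f_!F$.
\item If $a$ is maximal in a lower set $S$, then $\Gr_aF\simeq\cofib(F(S\setminus\{a\})\to F(S))$. In particular the functors $\Gr_a$ are jointly conservative.
\item $F$ is split if and only if every $F(a)\to\Gr_aF$ has a section, or equivalently every $F(I_{<a})\to F(a)$ has a retraction. Indeed, sections give a map $\bigoplus_a\gen a\Gr_aF\to F$, which is an equivalence by (3).
\end{enumerate}
\end{recollection}

\begin{lem}\label{lem:refine}
Let $f\colon I\to J$ be an injective morphism of finite posets. Then $F\colon I\to\cE$ is split if and only if $f_!F$ is split.
\end{lem}

\begin{proof}
The direct implication is clear. For the converse, we may replace the order of $J$ by a total order refining it. Number the elements $a_1,\dots,a_n$ of $I$ so that $f$ is increasing, and put $S_i=\{a_1,\dots,a_i\}$. Since $f_!F$ is split, $F(S_{i-1})\to F(S_i)$ has a retraction.

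Assume by induction that $F|_{S_{i-1}}$ is split. Then $F(I_{<a_i})\to F(S_{i-1})$ has a retraction, and hence so does $F(I_{<a_i})\to F(S_i)$. The last map factors through $F(a_i)$. Thus $F(I_{<a_i})\to F(a_i)$ has a retraction, and $F|_{S_i}$ is split.
\end{proof}

\subsection{Rotating orders on the line}

\begin{construction}\label{constr:line}
Fix non-zero real numbers $\lambda_1,\dots,\lambda_r$ and a finite set $I\subset\C^r$. Let $a\ne b$ in $I$, and let $j$ be the first index with $a_j\ne b_j$. For $s\in\R$, put
\[ a<_sb\quad\Longleftrightarrow\quad\re\big((a_j-b_j)e^{i\lambda_js}\big)<0 . \]
This is a partial order on $I$. Each relation is open in $s$. The order is total outside a closed discrete set $\Sigma\subset\R$, and is constant on the components of $\R\setminus\Sigma$. We obtain a constructible sheaf of posets on $(\R,\Sigma)$, whose category of exit paths is a zigzag.
\end{construction}

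All the transition maps of this sheaf are bijective. So for a cocartesian functor $F$, the object $\Gr_aF_s$ does not depend on $s$. By Lemma~\ref{lem:refine}, neither does the splitness of $F_s$.

\begin{prop}\label{prop:line}
In Construction~\ref{constr:line}, every cocartesian functor is punctually split.
\end{prop}

\begin{proof}
Suppose first that $r=1$. Choose $s_0\notin\Sigma$ and put $s_1=s_0+\pi/|\lambda_1|$. On $[s_0,s_1]$, each pair of distinct elements changes order exactly once. We show that $F_{s_1}$ is split for every cocartesian functor $F$ over $[s_0,s_1]$, by induction on the number of $u\in I$ with $\Gr_uF\not\simeq0$. If there is none, then $F\simeq0$. Otherwise let $v$ be the least such element for $<_{s_0}$, and put $V=F_{s_0}(v)\simeq\Gr_vF_{s_0}$.

Let $t\in\Sigma\cap[s_0,s_1]$ and let $s$ lie just to the left of $t$. By Recollection~\ref{rec:posets}(2,3), the cofibre of $F_t(v)\to F_s(v)$ is an iterated extension of objects $\Gr_uF$, where $u<_sv$ and $u,v$ are incomparable at $t$. Such a pair changes order at $t$, so $u<_{s_0}v$ and $\Gr_uF\simeq0$. Thus all the leftward arrows in the zigzag $s\mapsto F_s(v)$ are equivalences. The limit of this zigzag is therefore its first term $V$.

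By adjunction we get a morphism of cocartesian functors $\gen vV\to F$. It induces an equivalence on $\Gr_v$ at $s_0$, hence everywhere. Its cofibre $F'$ has one non-zero graded piece fewer than $F$, so $F'_{s_1}$ is split. We now check that every $F_{s_1}(u)\to\Gr_uF_{s_1}$ has a section. For $u<_{s_1}v$, this holds because $F_{s_1}$ and $F'_{s_1}$ agree strictly below $v$. For $u=v$, the section has just been constructed. For $u>_{s_1}v$, we have $u<_{s_0}v$ and so $\Gr_uF\simeq0$. This settles the case $r=1$.

We proceed by induction on $r$. Let $p\colon I\to J\subset\C$ be the first projection, where $J=p(I)$ is ordered using $\lambda_1$. For every $s$ the map $p$ is monotone, and $p(b)<_sp(a)$ implies $b<_sa$. The functor $p_!F$ is cocartesian, hence punctually split by the first case. For $v\in J$ and $a\in p^{-1}(v)$, put
\[ F^v_s(a)=\cofib\big(F_s(p^{-1}(J_{<_sv}))\to F_s(a)\big). \]
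This operation sends $\gen bV$ to $\gen bV$ if $p(b)=v$, and to $0$ otherwise. By Recollection~\ref{rec:posets}(1), it commutes with induction along exit paths. So $F^v$ is a cocartesian functor for $p^{-1}(v)\subset\C^{r-1}$. By induction it is punctually split.

Take $s\notin\Sigma$ and $a\in p^{-1}(v)$. The map $F_s(p^{-1}(J_{<v}))\to F_s(p^{-1}(J_{\le v}))$ has a retraction and factors through $F_s(a)$. Hence $F_s(a)\to F^v_s(a)$ has a section. So does $F^v_s(a)\to\Gr_aF^v_s\simeq\Gr_aF_s$. Therefore $F_s$ is split.
\end{proof}

\section{Stokes functors for arbitrary irregular values}\label{sec:nongood}

\subsection{Sheaves of irregular values}

\begin{recollection}[{\cite[\S10]{PT}}]\label{rec:values}
Consider on $\wt X$ the sheaf of holomorphic functions on $U$ modulo the locally bounded ones. A \emph{sheaf of irregular values} is a subsheaf $\sI$ with the following property: locally on $X$ and after a Kummer cover, it is the pullback of a subsheaf of sets of $\cO_X(*D)/\cO_X$ generated by finitely many sections. A Kummer cover induces a local homeomorphism of real blow-ups.

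Goodness is meant in the sense of \cite{MocWild}. Let $D=\{z_1\cdots z_l=0\}$ in coordinates centred at $\pi(x)$ on the Kummer cover. Goodness implies that for distinct $a,b\in\sI_x$,
\begin{equation}\label{eq:good}
a-b=u\,z^m\qquad\text{with $u$ a unit and } m\in\Z_{\le0}^l\setminus\{0\}.
\end{equation}
It is not assumed in this section.
\end{recollection}

\begin{lem}\label{lem:order}
For $a,b\in\sI_x$, we have $a\le_xb$ if and only if $\re(a-b)$ is bounded above near $x$. If $X$ is compact, $\sI$ is a constructible sheaf of posets for a finite subanalytic stratification.
\end{lem}

\begin{proof}
A bounded function has moderate growth. Conversely, assume that the definable function $\re(a-b)$ is not bounded above near $x$. By curve selection it tends to $+\infty$ along a definable arc ending at $x$. On this arc it grows like a negative power of the parameter, while the absolute value of an equation of $D$ decays like a positive power. So $e^{a-b}$ does not have moderate growth.

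If $X$ is compact, cover $\wt X$ by finitely many definable open sets $W$ on which $\sI$ is generated by finitely many definable sections. For two such sections, the set $\{x\in W\mid a\le_xb\}$ is definable by the first part. Choose a triangulation compatible with the $W$ and with all these sets. Then $\sI$ is constant on each open simplex.
\end{proof}

\subsection{The splitting condition is automatic}\label{subsec:splitting}

\begin{proof}[Proof of Theorem~\ref{thm:splitting}]
Let $F$ be cocartesian and let $x\in\wt X$. After pulling back to a Kummer cover, we may assume that $X$ is a polydisc in $\C^n$ centred at $\pi(x)$, that $D=\{z_1\cdots z_l=0\}$, and that $\sI$ is unramified. On the torus $\pi^{-1}(0)$, the sheaf of sets underlying $\sI$ is then constant. Let $I\subset\cO(*D)_0/\cO_0$ be its value. For $\theta\in\R^n$, let $x(\theta)\in\pi^{-1}(0)$ be the point with arguments $\theta_1,\dots,\theta_l$.

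Let $\Lambda\subset\Z^l\times\mathbb N^{n-l}$ be the set of exponents with a negative entry. For $m\in\Lambda$, let $\iota(m)$ be the position of the first negative entry. Order $\Lambda$ totally by comparing the tuples
\[ (\iota(m),\,m_{\iota(m)},\,m_1,\dots,m_n) \]
lexicographically. Let $f=\sum f_{m'}z^{m'}$ be a germ in $\cO(*D)_0\setminus\cO_0$. Its \emph{leading exponent} is the least $m\in\Lambda$ with $f_m\ne0$. We claim that
\begin{equation}\label{eq:leading}
\re f\text{ is bounded above near }x(\theta)\quad\Longrightarrow\quad\re\big(f_me^{i\gen{m,\theta}}\big)<0 .
\end{equation}
Put $\iota=\iota(m)$. No exponent of $f$ has a negative entry before position $\iota$. Hence $m$ minimizes $(m'_\iota,m'_1,\dots,m'_n)$ lexicographically among all the exponents $m'$ of $f$. These exponents have finitely many minimal elements for the product order. So we can choose $w\in\R_{>0}^n$, with $w_\iota$ very large and the other entries rapidly decreasing, such that $\gen{w,m}<0$ and $\gen{w,m}<\gen{w,m'}$ for every other exponent $m'$ of $f$.

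The arc $z_j=t^{w_j}e^{i\theta'_j}$ tends to $x(\theta')$ as $t\to0$, and along it
\[ f=f_me^{i\gen{m,\theta'}}\,t^{\gen{w,m}}\,(1+o(1)). \]
If $\re f$ is bounded above near $x(\theta)$, it follows that $\re(f_me^{i\gen{m,\theta'}})\le0$ for all $\theta'$ close to $\theta$. As $m\ne0$, the inequality is strict at $\theta$. This proves \eqref{eq:leading}.

Let $m^1<\dots<m^r$ be the leading exponents of the non-zero differences of elements of $I$. Write $x=x(\theta)$ and choose $v\in\R^n$ such that all the $\lambda_j=\gen{m^j,v}$ are non-zero. Embed $I$ in $\C^r$ by
\[ a\longmapsto\big(a_{m^j}\,e^{i\gen{m^j,\theta}}\big)_{1\le j\le r}. \]
The first coordinate at which $a$ and $b$ differ corresponds to the leading exponent of $a-b$.

Consider the analytic path $\gamma(s)=x(\theta+sv)$. By \eqref{eq:leading} and Lemma~\ref{lem:order}, the identity of $I$ is a morphism of sheaves of posets $h$ from $\gamma^{-1}\sI$ to the sheaf of Construction~\ref{constr:line}. Both sheaves are constructible with respect to some closed discrete subset of $\R$, and enlarging $\Sigma$ does not change the cocartesian functors. The functor $h_!\gamma^*F$ is cocartesian, hence split at $s=0$ by Proposition~\ref{prop:line}. By Lemma~\ref{lem:refine}, $F_x$ is split.
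\end{proof}

\subsection{Geometricity}\label{subsec:geometricity}

\begin{recollection}\label{rec:PT}
Let $\cI\to\Pi$ be a cocartesian fibration in finite posets over an $\infty$-category of exit paths. The following results require no level structure.
\begin{enumerate}
\item Cocartesian functors form a presentable stable $\infty$-category, closed under limits and colimits in $\Fun(\cI,\cE)$. Its formation commutes with tensoring by presentable stable $\infty$-categories \cite[\S5.2, \S7.2]{PT}.
\item If $\Pi$ is compact and $\cE=\Mod_k$, this $\infty$-category is of finite type over $k$ \cite[\S11]{PT}.
\item If Stokes functors have the properties listed in (1), then $\bSt_\cI$ is the moduli of objects of $\St_{\cI,\Mod_k}$ \cite[\S8.2]{PT}.
\end{enumerate}
The moduli of objects of a $k$-linear $\infty$-category of finite type is locally geometric and locally of finite presentation, with tangent complex $\Hom(F,F)[1]$ at $F$ \cite{TV}.
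\end{recollection}

\begin{proof}[Proof of Theorem~\ref{thm:geometricity}]
The $\infty$-category $\Pi_\infty(\wt X,P)$ is finite by \cite[Theorem 5.3.9]{HPT24}. So (1) and (2) follow from Theorem~\ref{thm:splitting} and Recollection~\ref{rec:PT}.

For (3), choose $u\in U$. The poset $\cI_u$ is a point. Evaluation there is a $k$-linear functor $\omega\colon\St_{\cI,\Mod_k}\to\Mod_k$ preserving limits and colimits. For a Stokes functor $F$, the objects $F_x(\cI_x)$ form a local system on the connected space $\wt X$. By splitness, every value $F_x(a)$ is then a retract of $\omega(F)$. In particular $\omega$ is conservative.

Let $G$ corepresent $\omega$. By the Barr--Beck theorem, $\St_{\cI,\Mod_k}$ is the $\infty$-category of modules over an associative $k$-algebra $R$ with underlying module $\omega(G)$. The algebra $R$ is connective. Indeed, truncation commutes with finite sums, so the objectwise connective cover $\tau_{\ge0}G$ is again a Stokes functor. The unit $k\to\omega(G)$ lifts to $\omega(\tau_{\ge0}G)$, which makes $G$ a retract of $\tau_{\ge0}G$.

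The values of $F\in\St_{\cI,A,\omega}$ are projective if and only if $\omega(F)$ is projective. So $\bSt^r_\cI$ is the preimage under $\omega$ of the open substack $\mathrm B\!\GL_r$ of the stack of perfect complexes. It is thus open, and it is the quotient by $\GL_r$ of the functor
\[ A\longmapsto\operatorname{Map}_{\mathrm{Alg}_k}(R,\mathrm M_r(A)). \]
Connective $k$-algebras are generated under colimits by the free algebra on one generator, for which this functor is $\A^{r^2}$. Derived affine schemes are closed under limits, so the functor is affine. It is of finite presentation, being a $\GL_r$-torsor over $\bSt^r_\cI$.
\end{proof}

\section{Enhanced sheaves and their moduli}\label{sec:enhanced}

In this section $X$ is a locally compact definable set.

\subsection{Enhanced sheaves with coefficients}

The following is the construction of \cite{Tamarkin,DK}, with coefficients in $A$.

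\begin{construction}
Consider sheaves on $X\times\R$ with values in $\Mod_A$ which are constructible, with perfect stalks, for a finite definable stratification. Let $*$ be convolution with compact supports in the variable $t\in\R$. Let $\sfT(X;A)$ be the full subcategory of those $F$ for which $F*A_{[0,\infty)}\to F$ is an equivalence.

For a locally closed definable $S\subset X$ and a continuous definable $\phi\colon S\to\R$, put
\[ e^\phi_S=A_{\{(x,t)\,\mid\,x\in S,\ t+\phi(x)\ge0\}} . \]
These objects generate $\sfT(X;A)$ as a thick subcategory. Indeed, constructible sheaves are generated by the $A_C$ for cells $C\subset X\times\R$, and $A_C*A_{[0,\infty)}$ is either zero or a shift of some $e^\phi_S$.

Let $T_c$ be translation by $c$ in $t$. For $c\ge0$, restriction $A_{[0,\infty)}\to A_{[c,\infty)}$ gives a natural map $\tau_c\colon F\to T_cF$. We define $\sfE(X;A)$ as the idempotent completion of the Verdier quotient of $\sfT(X;A)$ by the cofibres of all the $\tau_c$.
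\end{construction}

For $F,G\in\sfT(X;A)$ we have
\begin{equation}\label{eq:Hom}
\Hom_{\sfE(X;A)}(F,G)\simeq\colim_{c\to\infty}\Hom(T_{-c}F,G).
\end{equation}
To see this, note that the right hand side is represented by the ind-object $(T_cG)_c$. As a functor of $F$ it inverts every $\tau_c$, and the cofibre of $G\to(T_cG)_c$ is a filtered colimit of objects killed in the quotient.

For a continuous definable map $f$, the functors $f^*$ and $f_!$ preserve $\sfT$ and commute with the $\tau_c$. They therefore act on $\sfE$, compatibly with extension of scalars. The same holds for the \emph{twist} by a continuous definable $\phi\colon X\to\R$, that is, the direct image along $(x,t)\mapsto(x,t-\phi(x))$. Extension by zero from a locally closed subset is fully faithful by \eqref{eq:Hom}.

For closed definable sets $Z,Z'$, the complex $\Hom(A_Z,A_{Z'})$ is the complex of relative cochains $C^*(Z',Z'\setminus Z;A)$. Contracting the $t$-direction in \eqref{eq:Hom} gives
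\begin{equation}\label{eq:Hom-exp}
\Hom_{\sfE(X;A)}(e^\phi_S,e^\psi_S)\simeq\colim_{c\to\infty}C^*\big(S,\{\psi-\phi>c\};A\big).
\end{equation}
In particular, $e^\phi_S\simeq e^\psi_S$ in $\sfE(X;A)$ when $\phi-\psi$ is bounded.

\subsection{Finiteness}

Let $(W_c)_{c\ge1}$ be a decreasing definable family of open subsets of $X$, and put $\mathsf C(A)=\colim_c\sfE(W_c;A)$. The constant family gives $\sfE(X;A)$. Other families will give categories of germs.

\begin{lem}\label{lem:proper}
The $\Hom$ complexes of $\mathsf C(A)$ are perfect, and their formation commutes with extension of scalars.
\end{lem}

\begin{proof}
It is enough to treat $\Hom(F,G)$ for $F=e^\phi_S$ and $G\in\sfT(X;A)$. By cofinality, this complex is $\colim_c\Hom_{W_c\times\R}(T_{-c}F,G)$.

Let $Z$ be the closure of $\{x\in S,\ t+\phi(x)\ge0\}$ and put $Z_1=Z\setminus(S\times\R)$. Both sets are closed and stable under positive translations. The sheaf $F$ is the fibre of $A_Z\to A_{Z_1}$, and the transition maps of the colimit are induced by restrictions. Also, $G$ is in the thick subcategory generated by the $A_{Z'}$ with $Z'$ closed and definable. We are thus reduced to complexes of the form
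\[ \colim_cC^*(P_c,N_c;A),\qquad P_c=Z'\cap(W_c\times\R),\quad N_c=P_c\setminus T_{-c}Z, \]
where $(P_c)$ and $(N_c)$ are decreasing definable families.

Definable sets have finite homotopy type. So it suffices to show that in such a family the inclusion $N_{c'}\subset N_c$ is a homotopy equivalence for $c'\ge c\gg0$. By Hardt triviality, the total space $\mathcal N$ of the family over $[c,c']$ is a product. Hence $N_c\to\mathcal N$ and $N_{c'}\to\mathcal N$ are homotopy equivalences. Forgetting the parameter gives a retraction $\mathcal N\to N_c$ of the first map. It is thus a homotopy equivalence, and its composite with the second map is the inclusion.
\end{proof}

An \emph{exceptional collection} is a finite sequence $E_1,\dots,E_N$ in $\mathsf C(\Z)$ with $\Hom(E_i,E_i)=\Z$ and $\Hom(E_i,E_j)=0$ for $i>j$. We write $\gen{E_\bullet}_A\subset\mathsf C(A)$ for the thick subcategory that it generates.

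\begin{lem}\label{lem:open}
Let $E_\bullet$ be an exceptional collection and let $K\in\mathsf C(A)$. There is an open subset $V\subset\Spec A$ such that $K\otimes_AB\in\gen{E_\bullet}_B$ if and only if $\Spec B$ maps to $V$. Every object of $\gen{E_\bullet}_A$ is an iterated extension of objects $V_i\otimes E_i$ with $V_i\in\Perf_A$.
\end{lem}

\begin{proof}
Put $K_{N+1}=K$ and $K_i=\cofib(\Hom(E_i,K_{i+1})\otimes E_i\to K_{i+1})$. Then $\Hom(E_j,K_i)=0$ for $j\ge i$. So $K\in\gen{E_\bullet}_A$ if and only if $K_1\simeq0$, which gives the second assertion. By Lemma~\ref{lem:proper}, the construction commutes with extension of scalars. Take for $V$ the complement of the support of the perfect complex $\Hom(K_1,K_1)$.
\end{proof}

\begin{prop}\label{prop:exceptional}
Any finite set of objects $e^{\phi_i}_{S_i}$ of $\sfE(X;\Z)$ is contained in $\gen{E_\bullet}_\Z$ for an exceptional collection consisting of objects of the form $e^\phi_S$.
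\end{prop}

\begin{proof}
Choose a finite filtration of $X$ by closed definable subsets such that every $S_i$ is a union of successive differences. Let $S$ be one of these differences. Let $\mathcal G$ be the set of functions $\phi_i-\phi_j$ on $S$, for $S\subset S_i\cap S_j$.

Taking the closure of the graph of $(g)_{g\in\mathcal G}$ in a power of $[-\infty,\infty]$, we get a definable compactification $\overline S$ on which every $g\in\mathcal G$ extends continuously with values in $[-\infty,\infty]$. Triangulate $\overline S$ compatibly with $S$ and with the sets $\{g\ge0\}$ and $\{g=\infty\}$. Then pass to the barycentric subdivision, so that each $\{g=\infty\}$ is a full subcomplex.

Let $\sigma\subset S$ be an open simplex. The functions $\phi_i$ defined on $\sigma$ are totally ordered there. Keep one in each class modulo bounded functions. Suppose that $g\in\mathcal G$ is not bounded above on $\sigma$. Then $\overline\sigma\cap\{g=\infty\}$ is a single non-empty closed face. The sets $\overline\sigma\cap\{g>c\}$ form a fundamental system of neighbourhoods of this face in $\overline\sigma$. So do its convex neighbourhoods, and these meet $\sigma$ in non-empty convex sets. Hence
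\[ \colim_cC^*(\sigma,\sigma\cap\{g>c\};\Z)=0 . \]
By \eqref{eq:Hom-exp}, the $e^\phi_\sigma$ that we kept, listed by decreasing $\phi$, form an exceptional collection.

Order the simplices $\sigma$ first by the step $S$ containing them, and then by dimension. The union of each initial segment is closed in $X$. So there are no non-zero morphisms from an object extended by zero from $\sigma$ to one extended by zero from an earlier simplex. The concatenation of the above collections is therefore exceptional. Each $e^{\phi_i}_{S_i}$ is an iterated extension of its members.
\end{proof}

With Lemma~\ref{lem:open}, this also shows that the idempotent completion in the definition of $\sfE(X;A)$ adds no objects.

\subsection{The moduli stack}

\begin{thm}\label{thm:E}
The functor $\bE(X)\colon A\mapsto\sfE(X;A)^\simeq$ is a locally geometric derived stack locally of finite presentation over $\Z$, with tangent complex $\Hom(K,K)[1]$ at $K$. Moreover:
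\begin{enumerate}
\item Fully faithful exact linear functors $\sfE(X;A)\to\sfE(X';A)$, compatible with extension of scalars, induce an open immersion $\bE(X)\to\bE(X')$.
\item The class in $K_0(\sfE(X;\C))$ of a $\C$-point is locally constant on $\bE(X)_\C$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $E_\bullet$ be an exceptional collection. The endomorphism algebra of $\bigoplus E_i$ is proper over $\Z$ by Lemma~\ref{lem:proper}. It is triangular with diagonal $\Z^N$, so its reduced bar resolution relative to $\Z^N$ is finite, and it is smooth. By \cite[\S2.2]{TV}, a smooth and proper algebra is of finite type, and its pseudo-perfect modules over any $A$ are its perfect modules. By Lemma~\ref{lem:proper}, the latter form the $\infty$-category $\gen{E_\bullet}_A$. Thus $A\mapsto\gen{E_\bullet}_A^\simeq$ is a moduli of objects. It is locally geometric and locally of finite presentation, with the stated tangent complex.

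These subfunctors of $\bE(X)$ are open by Lemma~\ref{lem:open}. By Proposition~\ref{prop:exceptional} they form a filtered system with union $\bE(X)$. This proves the first assertion.

In (1), exceptional collections are sent to exceptional collections. So the image is a filtered union of open substacks. Assertion (2) follows from the second part of Lemma~\ref{lem:open}, because the Euler characteristic of a perfect complex is locally constant.
\end{proof}

\section{Stokes functors as enhanced sheaves}\label{sec:comparison}

Let $U$ be a smooth connected quasi-projective variety. From now on, a \emph{compactification} of $U$ is a smooth projective variety $Y\supset U$ such that $Y\setminus U$ is a strict normal crossing divisor. We fix one, together with a \emph{good} sheaf of irregular values $\sI$ on $\wt Y$.

\subsection{Two sheaves of categories}

Our sheaves take values in small idempotent complete stable $A$-linear $\infty$-categories. These form a compactly generated $\infty$-category, and $\wt Y$ is compact of finite dimension. So equivalences of sheaves can be checked on stalks.

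\begin{construction}
For definable open sets $V_1,V_2\subset U$, restriction gives an equivalence
\[ \sfE(V_1\cup V_2;A)\simeq\sfE(V_1;A)\times_{\sfE(V_1\cap V_2;A)}\sfE(V_2;A). \]
The inverse takes the pushout of the three extensions by zero. Hence the rule
\[ Z\longmapsto\colim_{W\supset Z}\sfE(W\cap U;A), \]
where $Z\subset\wt Y$ is compact and $W$ runs over its definable open neighbourhoods, is a $\mathcal K$-sheaf. By \cite[Theorem 7.3.4.9]{HTT} it comes from a sheaf $\fE$ on $\wt Y$ with
\[ \fE(\wt Y)=\sfE(U;A),\qquad\fE_x=\colim_{W\ni x}\sfE(W\cap U;A). \]
Using balls of radius $1/c$ around $x$, we see that Lemmas~\ref{lem:proper} and~\ref{lem:open} apply to $\fE_x$. For $a\in\sI_x$ we write $e^a\in\fE_x$ for the germ of $e^{\re a}_{W\cap U}$.
\end{construction}

\begin{construction}
For a finite poset $I$, the functor $a\mapsto\gen aA$ exhibits $\Fun(I,\Perf_A)$ as the free idempotent complete stable $A$-linear $\infty$-category on $I^\op$. Let $\fF$ be the sheaf freely generated in the same sense by $\sI^\op$. It is constructible, and under exodromy it corresponds to $x\mapsto\Fun(\cI_x,\Perf_A)$, with transition functors $\gamma_!$. Its global sections are the cocartesian functors with perfect values. By Theorem~\ref{thm:splitting},
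\[ \fF(\wt Y)=\St_{\cI,A,\omega}. \]

By \eqref{eq:Hom-exp}, the mapping spaces between the objects $e^\phi_{W\cap U}$ are discrete over $\Z$. When $\psi-\phi$ is bounded above, the class $1\in H^0(W\cap U;\Z)$ defines a morphism $e^\phi_{W\cap U}\to e^\psi_{W\cap U}$. These morphisms are stable under composition and restriction. They define a contravariant functor, natural in $W$, on the poset of continuous definable functions modulo bounded ones. After extending scalars and sheafifying, Lemma~\ref{lem:order} gives a morphism $\sI^\op\to\fE$ sending $a$ to $e^a$. It extends to a morphism
\[ \rho\colon\fF\to\fE \]
compatible with extension of scalars.
\end{construction}

\subsection{The open immersion}

\begin{thm}\label{thm:comparison}
The functor $\rho\colon\St_{\cI,A,\omega}\to\sfE(U;A)$ is fully faithful. For $K\in\sfE(U;A)$, the following are equivalent:
\begin{enumerate}
\item $K$ lies in the essential image of $\rho$;
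\item every germ $K_x$, $x\in\wt Y$, is a sum $\bigoplus_{a\in\sI_x}V_a\otimes e^a$ with $V_a\in\Perf_A$;
\item every germ $K_x$ lies in the thick subcategory generated by the $e^a$, $a\in\sI_x$.
\end{enumerate}
The induced morphism $\bSt_\cI\to\bE(U)$ is an open immersion.
\end{thm}

\begin{proof}
We first show that for $a,b\in\sI_x$,
\begin{equation}\label{eq:germ-Hom}
\Hom_{\fE_x}(e^a,e^b)\simeq
\begin{cases}A&\text{if }b\le_xa,\\0&\text{otherwise.}\end{cases}
\end{equation}
By \eqref{eq:Hom-exp}, this complex is the colimit over $W$ and $c$ of the cochains of $W\cap U$ relative to $\{\re(b-a)>c\}$. We may work on a Kummer cover and take for $W$ small polysectors. Then $W\cap U$ is convex in the coordinates $(\log|z_j|,\arg z_j)_{j\le l}$ and $(z_j)_{j>l}$. If $b\le_xa$, the set $\{\re(b-a)>c\}$ is eventually empty, and we get $A$.

Otherwise this set is never empty, by Lemma~\ref{lem:order}. Absorbing the unit of \eqref{eq:good} in a coordinate, we may assume that $b-a=z^m$. The functions $\ell=\log|z^m|$ and $\vartheta=\arg z^m$ are linear in the above coordinates, and $\vartheta$ varies in an interval of length less than $\pi$ when $W$ is small. For $c>0$, our set is
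\[ \{\cos\vartheta>0,\ \ \ell+\log\cos\vartheta>\log c\}. \]
It is convex because $\log\cos$ is concave. So the relative cochains vanish, which proves \eqref{eq:germ-Hom}.

The right hand side of \eqref{eq:germ-Hom} is $\Hom(\gen aA,\gen bA)$. Hence $\rho$ is fully faithful on stalks. It is therefore an equivalence from $\fF$ onto the full subsheaf of $\fE$ defined by condition (3). Taking global sections gives full faithfulness and (1)$\Leftrightarrow$(3). Punctual splitness gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is clear.

It remains to prove openness. Fix $K\in\sfE(U;A)$. By \eqref{eq:germ-Hom}, the $e^a$ form an exceptional collection of germs at $x$ when suitably ordered. Let $V_x\subset\Spec A$ be the open set that Lemma~\ref{lem:open} attaches to $K_x$. Then $K\otimes_AB$ satisfies (3) if and only if $\Spec B$ maps into $V=\bigcap_xV_x$.

Let $\mathfrak p\in V$. For each $x$, choose a principal open neighbourhood $\Spec A_x\subset V_x$ of $\mathfrak p$. The germ of $K\otimes_AA_x$ at $x$ is built from the $e^a$ by finitely many shifts, cofibres and retracts. The same is then true on a neighbourhood $W_x$ of $x$ over which the $a$ extend to sections of $\sI$. Thus $\Spec A_x\subset V_y$ for all $y\in W_x$. Finitely many $W_x$ cover $\wt Y$, and the intersection of the corresponding $\Spec A_x$ lies in $V$. So $V$ is open.
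\end{proof}

\begin{rem}
Goodness is needed for \eqref{eq:germ-Hom}. Take $a=z_2^2/z_1$ and a point $x$ above the origin. Near $x$, the set $\{\re a>c\}$ has two components. So $\Hom_{\fE_x}(e^0,e^a)\ne0$, although $0$ and $a$ are incomparable. Thus the method of this section does not recover Theorem~\ref{thm:geometricity}.
\end{rem}

\subsection{Change of compactification}

Let $g\colon Y'\to Y$ be a morphism of compactifications of $U$. Pulling back the irregular values gives a good sheaf $\sI'$ on $\wt Y'$.

\begin{lem}\label{lem:modification}
We have $\bSt_\cI=\bSt_{\cI'}$ as open substacks of $\bE(U)$.
\end{lem}

\begin{proof}
Let $\wt g\colon\wt Y'\to\wt Y$ be the induced proper surjection and let $x=\wt g(x')$. Let $a\ne b$ in $\sI_x$. By \eqref{eq:good}, $|a-b|$ tends to infinity at $x$ and $\arg(a-b)$ has a limit $\vartheta$ there. The same holds at $x'$, with the same limit. So $a$ and $b$ remain distinct at $x'$, and at both points $a<b$ is equivalent to $\cos\vartheta<0$. Hence $\sI'=\wt g^{-1}\sI$ as sheaves of posets, and $\fF'=\wt g^*\fF$.

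If $W$ is a small polysector around $x$, then $\wt g^{-1}(W)$ is a manifold with corners whose interior is $W\cap U$. It is thus contractible. These sets form a fundamental system of neighbourhoods of $\wt g^{-1}(x)$. This fibre is a compact polyhedron, hence a retract of one of them, hence contractible.

By proper base change for constructible sheaves of $\infty$-categories \cite[\S2.5]{PT}, the unit $\fF\to\wt g_*\wt g^*\fF$ is an equivalence. On global sections it is compatible with the two functors $\rho$, since both are induced by $a\mapsto e^a$.
\end{proof}

\section{Stokes data and holonomic \texorpdfstring{$\cD$}{D}-modules}\label{sec:holonomic}

In this section varieties are smooth and quasi-projective, $X$ is connected, and $\cD$-modules are algebraic.

\subsection{The Riemann--Hilbert correspondence}

By \cite[Proposition 4.7.9 and \S4.9]{DK} and \eqref{eq:Hom}, the homotopy category of $\sfE(X;\C)$ is the category of $\R$-constructible enhanced ind-sheaves on a compactification of $X$ that are extended by zero from $X$. We use the following known results.

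\begin{recollection}\label{rec:RH}
\hfill
\begin{enumerate}
\item The enhanced solution functor $\Sol$ is a contravariant, exact and fully faithful functor from $D^b_{\mathrm{hol}}(\cD_X)$ to the homotopy category of $\sfE(X;\C)$. Up to shifts, it turns the derived $\cO$-module inverse image into $f^*$ and the direct image $f_+$ into $f_!$. It turns the twist by $e^h$, for $h\in\cO(X)$, into the twist by $\re h$. For $x\in X$,
\[ \colim_{W\ni x}\Hom_{\sfE(W;\C)}(e^0_W,\Sol M)\simeq R\mathcal Hom_{\cD}(M^{\mathrm{an}},\cO^{\mathrm{an}})_x . \]
See \cite[\S9]{DK}, and \cite{Ito23} for the algebraic setting.

\item Let $E$ be a flat bundle on $U$. Every compactification of $U$ is dominated by one on which $E$ has good formal structure \cite{Kedlaya,MocWild}. On the latter, $\Sol(E)$ satisfies condition (2) of Theorem~\ref{thm:comparison} for a good sheaf $\sI$, with all $V_a$ in degree $0$. Conversely, every object of $\sfE(U;\C)$ of this form is $\Sol(E)$ for a flat bundle $E$. See \cite[\S3, in particular Lemma 3.16]{Ito20} and \cite{Ito23}.

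\item The function $x\mapsto\chi\big(R\mathcal Hom_\cD(M^{\mathrm{an}},\cO^{\mathrm{an}})_x\big)$ determines the characteristic cycle of a holonomic module $M$ \cite{Kashiwara}.
\end{enumerate}
\end{recollection}

\subsection{The moduli of holonomic complexes}\label{subsec:Irr}

\begin{defin}\label{def:Irr}
A \emph{type} $\tau$ on $X$ consists of a finite filtration of $X$ by closed subvarieties with smooth connected successive differences $U_i$, together with a compactification of each $U_i$ and a good sheaf of irregular values $\sI_i$ on it. An object $K\in\sfE(X;A)$ has type $\tau$ if every $K|_{U_i}$ comes from a Stokes functor for $\sI_i$, in the sense of Theorem~\ref{thm:comparison}. We let $\bIrr(X)\subset\bE(X)$ be the subfunctor of objects which have some type Zariski locally on $\Spec A$.
\end{defin}

\begin{proof}[Proof of Theorem~\ref{thm:Irr}]
The objects of type $\tau$ form the preimage of $\prod_i\bSt_{\cI_i}$ under the restriction map $\bE(X)\to\prod_i\bE(U_i)$. This preimage is open by Theorem~\ref{thm:comparison}. So $\bIrr(X)$ is open in $\bE(X)$, and (1) follows from Theorem~\ref{thm:E}. Types with one stratum give (2).

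Let $M\in D^b_{\mathrm{hol}}(\cD_X)$. Choose the $U_i$ so that the cohomology modules of the inverse image of $M$ on each $U_i$ are flat bundles. Apply Recollection~\ref{rec:RH}(2) to their direct sum, obtaining $\sI_i$. Condition (3) of Theorem~\ref{thm:comparison} is stable under retracts, shifts and extensions. Hence $\Sol(M)$ has the resulting type.

Conversely, let $K\in\sfE(X;\C)$ have type $\tau$. It is an iterated extension of the extensions by zero of objects $\rho(F_i)$, where $F_i$ is a Stokes functor on $U_i$. Objectwise truncation preserves Stokes functors. So $F_i$ is an iterated extension of shifts of Stokes functors concentrated in degree $0$. These come from flat bundles by Recollection~\ref{rec:RH}(2). By Recollection~\ref{rec:RH}(1), the image of $\Sol$ is a full triangulated subcategory stable under extension by zero. It therefore contains $K$. The description of the tangent complex follows from full faithfulness of $\Sol$.
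\end{proof}

\subsection{The moduli of holonomic modules}\label{subsec:Hol}

We shall turn any holonomic module into a flat bundle on an affine space. We first check that the class of a module detects the properties involved. By Recollection~\ref{rec:RH}(1), equality of classes is preserved by inverse images, direct images and exponential twists, hence also by partial Fourier transforms.

\begin{lem}\label{lem:class}
Let $M,N$ be holonomic modules on a connected variety $U$ with $[M]=[N]$.
\begin{enumerate}
\item $M$ and $N$ have the same characteristic cycle, and in particular the same support.
\item If $\Sol(M)$ is a point of $\bSt^r_\cI$ for a good sheaf $\sI$ on a compactification $Y$, so is $\Sol(N)$.
\item Let $p\colon U\to X$ be a Zariski locally trivial $\A^d$-bundle. If $M$ is the pullback of a holonomic module on $X$, so is $N$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:proper}, the Euler characteristic of the complex of morphisms from a fixed germ is a well-defined additive function on $K_0$. So (1) follows from Recollection~\ref{rec:RH}(1,3).

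In (2), $M$ is a flat bundle of rank $r$. By (1), so is $N$. Choose $Y'\to Y$ on which $M\oplus N$ has good formal structure, with sheaf of irregular values $\mathscr J$. At each $x\in\wt Y'$, the germs of $\Sol(M)$ and $\Sol(N)$ have the form $\bigoplus_{a\in\mathscr J_x}V_a\otimes e^a$ with the $V_a$ in degree $0$. By \eqref{eq:germ-Hom}, the numbers $\sum_{a\le_xb}\dim V_a$ depend only on the class. They determine the $\dim V_a$. Hence the two germs are isomorphic.

By Lemma~\ref{lem:modification}, $\Sol(M)$ lies in $\bSt_{\cI'}$. By Theorem~\ref{thm:comparison} this is a condition on germs, so $\Sol(N)$ lies in $\bSt_{\cI'}=\bSt_\cI$ as well. As $N$ is a flat bundle of rank $r$, it gives a point of $\bSt^r_\cI$.

In (3), we must show that the adjunction map $p^*\mathcal H^{-d}p_+N\to N$ is an isomorphism. This is local on $X$, so assume that $U=X\times\A^d$. By Kashiwara's equivalence, a holonomic module is a pullback if and only if its Fourier transform along $\A^d$ is supported on $X\times\{0\}$. Now apply (1) to the Fourier transforms of $M$ and $N$.
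\end{proof}

The next lemma is Noether normalization for the Weyl algebra, and is presumably known to experts.

\begin{lem}\label{lem:noether}
Let $N$ be a holonomic module on $\A^n$. For a general quadratic form $q$, the Fourier transform of the twist of $N$ by $e^q$ is a flat bundle.
\end{lem}

\begin{proof}
Choose a good filtration of $N$ for the Bernstein filtration. The support of $\operatorname{gr}N$ is a cone $C\subset\C^{2n}$ of dimension at most $n$, in coordinates $(x,\xi)$. For a fixed $(x,\xi)\ne0$, the symmetric matrices $Q$ with $\xi+Qx=0$ form a set which is empty if $x=0$, and of codimension $n$ otherwise. Since $\dim\mathbb P(C)\le n-1$, a general $Q$ satisfies $C\cap\{\xi+Qx=0\}\subset\{0\}$.

By the graded Nakayama lemma, $\operatorname{gr}N$ is then finite over $\C[\xi+Qx]$. So $N$ is finite over the commutative algebra $\C[\partial+Qx]$. With $q=\frac12x^{\mathsf t}Qx$, this says that the twist of $N$ by $e^q$ is finite over $\C[\partial]$. Its Fourier transform is thus $\cO$-coherent.
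\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Hol}]
Let $M$ be a holonomic module of class $\nu$. By Jouanolou's lemma \cite{Jouanolou}, there is a Zariski locally trivial $\A^d$-bundle $p\colon X'\to X$ with $X'$ affine. Choose a closed immersion $i\colon X'\to\A^n$ and apply Lemma~\ref{lem:noether} to $i_+p^*M$. Let $\Phi$ be the twist by $e^q$ followed by the Fourier transform. It is an autoequivalence of the category of holonomic modules on $\A^n$. Put $\Theta=\Phi\,i_+p^*$. Then $\Theta M$ is a flat bundle, of rank $r$ say. By Recollection~\ref{rec:RH}(2), $\Sol(\Theta M)$ is a point of $\bSt^r_\cI$ for a good sheaf $\sI$ on a compactification of $\A^n$.

By Recollection~\ref{rec:RH}(1), we have $\Sol\circ\,\Theta\simeq\theta\circ\Sol$, where $\theta$ is, up to a shift, the composite of $p^*$, $i_!$, the twist by $\re q$, and the enhanced Fourier transform. The last functor is obtained by pulling back to $\A^n\times\A^n$, twisting by $\pm\re\gen{x,\xi}$ and applying $\mathrm{pr}_{2!}$. All these functors are defined over every $A$.

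The functors $p^*$ and $i_!$ are fully faithful by \eqref{eq:Hom}, with left inverses $p_![2d]$ and $i^*$. The twist is invertible. So is the Fourier transform \cite{Tamarkin,KS}: its composite with the transform of opposite sign is a shift, because a closed half-space has no compactly supported cohomology. Thus $\theta$ is injective on $K_0$. By Theorem~\ref{thm:E}(1), it is an open immersion $\bE(X)\to\bE(\A^n)$.

We now work over $\C$, where open substacks are determined by their $\C$-points. Let $\mathcal Z\subset\bSt^r_\cI$ be the locus of class $\theta(\nu)$. By Theorem~\ref{thm:E}(2) it is open and closed in $\bSt^r_\cI$. In particular it is open in $\bE(\A^n)_\C$.

If $M'$ is a holonomic module on $X$ of class $\nu$, then $\theta\Sol(M')\in\mathcal Z$ by Lemma~\ref{lem:class}(2). Conversely, a $\C$-point of $\mathcal Z$ is $\Sol(N)$ for a flat bundle $N$ with $[\Phi^{-1}N]=[i_+p^*M]$. By Lemma~\ref{lem:class}(1) and Kashiwara's equivalence, $\Phi^{-1}N=i_+N'$, and then $[N']=[p^*M]$. By Lemma~\ref{lem:class}(3), $N=\Theta M'$ for a holonomic module $M'$ on $X$. Its class is $\nu$, since $\theta$ is injective on $K_0$.

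It follows that $\mathcal Z$ is contained in the image of $\theta$, and that the open substack
\[ \bHol_\nu(X):=\theta^{-1}(\mathcal Z)\simeq\mathcal Z \]
has as $\C$-points exactly the holonomic modules of class $\nu$. It is therefore independent of the choices, and it lies in $\bIrr(X)_\C$ by Theorem~\ref{thm:Irr}. These substacks are pairwise disjoint, and $\bHol(X)$ is their union. By Theorem~\ref{thm:geometricity}(3), $\mathcal Z\simeq[\Spec B/\GL_r]$ with $B$ of finite presentation. So its truncation has the good moduli space $\Spec(\pi_0B)^{\GL_r}$, which is of finite type.

By the proof of Theorem~\ref{thm:geometricity}(3), Stokes functors in degree $0$ are the modules over the algebra $\pi_0R$. Closed orbits correspond to semisimple modules \cite{Artin}. It remains to compare this with semisimplicity of $\cD_X$-modules.

A short exact sequence of holonomic modules, or of Stokes functors in degree $0$, is a distinguished triangle of enhanced sheaves with all three terms of the given kind. The sum of its outer terms has the same class as its middle term. Suppose that the middle term corresponds to a point of $\mathcal Z$. By the above, the outer terms are then both Stokes functors in degree $0$ and images of holonomic $\cD_X$-modules, since both properties pass to direct summands. So the two kinds of short exact sequences with this middle term correspond to each other, and one splits if and only if the other does. Hence the two notions of semisimplicity agree.
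\end{proof}

\end{document}
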